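\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\sn}{\par\smallskip\noindent}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\VF}{\mathrm{VF}}
\newcommand{\rv}{\mathrm{rv}}
\newcommand{\Isp}{\mathrm{I}_{\mathrm{sp}}}

\begin{document}
\title[The Hrushovski--Kazhdan isomorphism]{Distances and the Hrushovski--Kazhdan isomorphism in positive characteristic}
\author{Claude}
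\date{Autonomous unpublished manuscript}

\begin{abstract}
Hrushovski and Kazhdan classified the definable sets in algebraically closed valued fields of residue characteristic $0$, up to definable bijection, in terms of the residue field and the value group. In positive characteristic their method is blocked by wild ramification and the defect. We prove that the classification nevertheless holds, as an isomorphism of semirings, over every algebraically closed nontrivially valued field of characteristic $p>0$. The main step decomposes an arbitrary definable set into polydiscs. It uses the Frobenius to pull apart the finitely many distances between suitable coordinates and their conjugates.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $(K,v)$ is an algebraically closed field of characteristic $p>0$ with a nontrivial valuation of any rank, and $\U$ is a large algebraically closed valued extension of it. We write $\cO$, $\cM$, $\kk$ and $\Gamma$ for the valuation ring, valuation ideal, residue field and value group of $\U$. We set $\RV=\U^\times/(1+\cM)$, with quotient map $\rv$ and $\rv(0)=0$. The induced map $\RV\to\Gamma$ is again called $v$.

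Let $K_+\VF$ be the semiring of $K$-definable subsets of the spaces $\U^n$ up to $K$-definable bijection. Let $\RV[e]$ be the class of $K$-definable sets $Y\subseteq\RV^m$, $m$ arbitrary, which admit a $K$-definable map $f:Y\to\RV^e$ with finite fibers. Their classes $[Y]_e$ up to $K$-definable bijection generate a graded semiring $K_+\RV[*]$. The \textbf{lift} of $(Y,f)$ is
\[
\LL(Y,f)\>:=\>\{(x,y)\in\U^e\times Y\mid \rv(x)=f(y)\}\>,
\]
a family of open polydiscs indexed by $Y$. Being finite over $\U^e$, it is definably isomorphic to a subset of some $\U^n$, by Galois theory. The classes
\[
\tau:=[\{1\}]_1\qquad\mbox{and}\qquad \bh:=[\{r\in\RV\mid vr>0\}]_1
\]
lift to $1+\cM$ and $\cM\setminus\{0\}$. We denote by $\Isp$ the semiring congruence generated by $\tau\sim 1+\bh$.

In residue characteristic $0$, Hrushovski and Kazhdan \cite{HK} proved that $\LL$ induces an isomorphism $K_+\RV[*]/\Isp\to K_+\VF$. This is the basis of their theory of motivic integration. It has been reworked by Yin \cite{Y} and extended to Hensel minimal fields by Stout and Vermeulen \cite{SV}, always in characteristic $0$. Progress in positive characteristic is the first of the hopes listed in the introduction of \cite{HK}. Two ingredients of their proof fail there:
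\sn
$\bullet$ \ the average of a finite set, which provides centers for definable closed balls,
\sn
$\bullet$ \ the triviality of finite definable covers of a ball without algebraic points.
\sn
The map $X^p-X$ is a counterexample to the second. The failure of the first is caused by the defect. If $vx<0$, $vx\notin vK$ and $\vartheta^p-\vartheta=x$, then the ball $\vartheta+\cO$ is definable over $K(x)$, but none of its points is. We prove that the conclusions survive.

\begin{theorem}\label{MT1}
Take a $K$-definable set $X\subseteq\U^n$ and a $K$-definable map $\rho:X\to\RV^m$. Then there are $Y_e\in\RV[e]$, maps $f_e$ as above, and a $K$-definable bijection
\[
X\>\longrightarrow\>\bigsqcup_{e=0}^n\LL(Y_e,f_e)
\]
which turns $\rho$ into a function of $y$ alone.
\end{theorem}

\begin{theorem}\label{MT2}
The class of $\LL(Y,f)$ depends only on $[Y]_e\,$, and $\LL$ induces an isomorphism of semirings
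\[
K_+\RV[*]/\Isp\>\longrightarrow\>K_+\VF\>.
\]
\end{theorem}

Our approach has parallels in the work of Blaszczok and Kuhlmann \cite{BK} on the \textbf{distance} of an element $a$ from a field $E$, the cut induced by the values $v(a-c)$, $c\in E$. They pass to the ramification field, over which finite extensions are towers of steps of degree $p$, and show that only finitely many essentially distinct distances occur. They also exploit that polynomials (by Kaplansky's lemmas) and $p$-th roots change distances only by shifts and powers of $p$.

Here we deal with definable sets. Working over $\RV$ amounts to working over the ramification field, and the conjugates of an element over $\RV$ fill the ball given by its distance. In Section~\ref{sectdisc} we use this to cut wild covers of the line into discs. In Section~\ref{sectdec} we write a definable set as a family of quotients of polydiscs by $p$-groups. Only finitely many distances between a coordinate and its conjugates occur on each polydisc. We separate them by taking $p$-th roots, and can then form the quotient in steps of degree $p$. This gives Theorem~\ref{MT1}. In Section~\ref{sectint} we construct the inverse of $\LL$.

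The closest earlier result in positive characteristic is Temkin's inseparable local uniformization \cite{T}. It provides a good neighborhood of each valuation, whereas Theorem~\ref{MT1} requires a partition. Our cover by polydiscs is modeled on de Jong's Galois alterations \cite{dJ}, and the single step of degree $p$ is close to a theorem of Kir\'aly and L\"utkebohmert \cite{KL}. The plan of Section~\ref{sectint}, to treat one variable at a time and then to exchange two variables, is that of \cite{HK}.

Note that our bijections involve the Frobenius. We make no claim about the variants of Theorem~\ref{MT2} with volume forms, nor about mixed characteristic.

\section{Preliminaries}
We refer to \cite{EP} for valuation theory, and to \cite{HHM} and \cite[Sections 2 and 3]{HK} for the model theory of algebraically closed valued fields.

\subsection{Definable sets}
We take $\U$ to be saturated (cf.\ \cite{HaK}). Definable sets may have parameters and may lie in imaginary sorts. All parameter sets contain $K$ and have smaller cardinality than $\U$. The letter $E$ denotes such a subfield of $\U$, and $M$ its algebraic closure, which is an elementary substructure.

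A \textbf{ball} is a singleton, or an open or closed ball with radius in $\Gamma$. Two balls have the same \textbf{size} if they are translates of each other. For a finite nonempty $S\subset\U$, an \textbf{$S$-ball} is a maximal ball disjoint from $S$. It has the form $c+\rv^{-1}(r)$ with $c\in S$. Quantifier elimination gives the following facts in every characteristic.
\sn
(F1) \ Every definable subset of $\U$ is, for some $S$, a union of $S$-balls and points of $S$. If $X$ is a definable subset of a ball $B$, then exactly one of $X$ and $B\setminus X$ is covered by finitely many proper subballs. In the second case we call $X$ \textbf{generic} in $B$.
\sn
(F2) \ The sorts $\kk$ and $\Gamma$ are stably embedded and orthogonal, and carry the pure structure of a field and of an ordered group.
\sn
(F3) \ The sort $\RV$ is stably embedded. The type of a tuple $a$ from $\U$ over $E\cup\RV$ is determined by the elements $\rv(P(a))$, $P$ a polynomial over $E$.

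\smallskip
Let $\cG=\cG_E$ be the group of automorphisms of $\U$ which fix $M\cup\RV$ pointwise. By stable embeddedness, its orbits are the types over $M\cup\RV$ (\cite[Appendix]{CH}). A definable set is \textbf{internal} if it is a definable image of a subset of some $\RV^m$. An $M$-definable set is internal if and only if $\cG$ fixes it pointwise. Internal subsets of $\U^n$ are finite.

A \textbf{line} is a definable set $L$ with a nonempty definable family of bijections $\kk\to L$, any two of which differ by a map $\xi\mapsto a\xi^{p^j}+b$, $j\in\Z$. For example, the maximal open subballs of a closed ball $B$ form a line $\bar B$. A \textbf{line bundle} is a definable map whose fibers are lines, uniformly definably.

A condition is \textbf{finitary} if it is a possibly infinite disjunction of first order conditions. Being finite, internal or a line are examples. By compactness, quantifying over a definable set preserves this property. Also by compactness, if for every tuple $x$ there are $E(x)$-definable objects with some finitary property, then they can be chosen uniformly in $x$.

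\subsection{Distances}
For $t\in\U\setminus M$ we consider the set of elements which are closer to $t$ than the distance of $t$ from $M$:
\[
Q_t\>:=\>\{t'\in\U\mid v(t'-t)>v(t-c)\mbox{ for all }c\in M\}\>.
\]
By (F3), this is the $\cG$-orbit of $t$. If $M(t)|M$ is not immediate, then $Q_t$ is a ball $c+\rv^{-1}(r)$ with $c\in M$. Otherwise it is not definable. A ball is \textbf{free} (over $E$) if it has no point in $M$. The free balls around $t$ are those contained in $Q_t\,$, and each of them lies in a free open ball. Compactness yields:

\begin{lemma}\label{spread}
If a finitary condition over $M$ holds for all free open balls, then there is a finite $E$-definable set $S\subset M$ such that it holds for all open balls disjoint from $S$.
\end{lemma}

\begin{lemma}\label{cong}
Take a definable relation which restricts to a $\cG$-invariant equivalence relation on $Q_t$ with more than one class. Then each class is a finite union of maximal balls, and all of these have the same size.
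\end{lemma}
\begin{proof}
Write a class as $X\cap Q_t$ with $X$ definable. As $\Gamma$ is o-minimal, each point of the class lies in a largest ball contained in $X$, and this ball lies in $Q_t\,$. Its size is independent of the point and the class, since $\cG$ is transitive. Choose $S$ for $X$ as in (F1). A maximal ball which misses $S$ is an $S$-ball. So if there are infinitely many maximal balls, then infinitely many belong to $\bar B$ for one closed ball $B\subseteq Q_t\,$. Then the class is generic in $B$. By transitivity, so is the class of every point of $B$. Hence $B$ lies in one class, contradicting maximality.
\end{proof}

The next lemma resembles the formula for the distance of $f(a)$ used in \cite{BK}.

\begin{lemma}\label{balls}
Take $t,t'\notin M$ and a map $g:Q_t\to Q_{t'}$ with $g(t)=t'$, given by a formula over $M\cup\RV$.
\sn
a) \ The preimage of a ball $\beta\subseteq Q_{t'}$ is a finite union of balls, each mapped onto $\beta$.
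\sn
b) \ The map $B\mapsto g(B)$ is a bijection from the free balls around $t$ to the free balls around $t'$. It preserves singletons, open balls and closed balls.
\end{lemma}
\begin{proof}
The elements $t$ and $t'$ are interalgebraic over $M$. So the fibers of $g$ all have the same finite cardinality, and $Q_t$ is a ball if and only if $Q_{t'}$ is.
\sn
a): \ Pull back the partition of $Q_{t'}$ into balls of the size of $\beta$. By Lemma~\ref{cong}, $g^{-1}(\beta)$ consists of finitely many maximal balls $B_i\,$. The stabilizer of $\beta$ permutes them transitively. One of the $g(B_i)$ is generic in $\beta$, hence all are. Their intersection is therefore nonempty. Being invariant, it equals $\beta$.
\sn
b): \ Take a ball $B\subseteq Q_t$ and the smallest ball $\beta$ containing $g(B)$. By a) and (F1), $g(B)$ is generic in $\beta$, and $B$ lies in some $B_i\,$. If $B\ne B_i\,$, then $B_i$ contains infinitely many disjoint conjugates of $B$. Their images are all generic, which contradicts the bound on the fibers. So $B=B_i\,$, and we obtain the bijection. In the chain of balls around a point, the closed ones are those with an immediate predecessor.
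\end{proof}

\begin{lemma}\label{lines}
If two line structures on a set $L$ are invariant under a subgroup of $\cG$ which acts transitively on $L$, then their union is a line structure.
\end{lemma}
\begin{proof}
A transition map between them is a definable bijection of $\kk$. Outside of a finite set it equals $m(\xi^{p^j})$ for a M\"obius transformation $m$. The exceptional points, including a pole of $m$, form a finite invariant subset of $L$. So there are none, and $m$ is affine.
\end{proof}

\subsection{The ramification field}
The ramification group of a henselian field consists of the automorphisms which act trivially on $\RV$. So by (F3), the elements of $\U$ definable over $E\cup\RV$ form the perfect hull of the absolute ramification field $E^r$.

We need two theorems of Kuhlmann on a valued function field $F|M$ of transcendence degree $1$. If $F|M$ is immediate, then $F\subset M(t)^h$ for some $t\in F$ (\cite[Theorem~1.1]{Ku2}). If it is not, then $F$ is a defectless field (\cite[Theorem~1.1]{Ku1}). In the second case, choose $t\in F$ such that $vt$ generates $vF/vM\ne 0$, or such that the residue of $t$ is a separating transcendental element of the residue field extension. Then $F^h|M(t)^h$ is unramified. In all cases, $F\subset M(t)^r$.

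\begin{lemma}\label{chart}
Take $x\in\U\setminus M$ and an imaginary element $z$ fixed by $\cG_{E(x)}$ such that $x$ is definable over $M$ and $z$. Then $z$ is interdefinable over $M\cup\RV$ with some $t\in\U$. We may assume that the irreducible equation of $(x,t)$ over $M$ is separable in both variables.
\end{lemma}
\begin{proof}
Write $z=g(x,c)$ with $c$ a tuple algebraic over $M(x)$ and $g$ definable over $M\cup\RV$. The conjugates $c'$ of $c$ over $M(x)$ with $g(x,c')=z$ form a finite set, which is coded by a tuple $c^*$ of field elements. Then $z$ is interdefinable with $(x,c^*)$. Choose $t$ as above for $F=M(x,c^*)$. For the last assertion, replace $t$ by a suitable $t^{p^j}$, $j\in\Z$.
\end{proof}

We call a function $g$ with values in $\U$ \textbf{steady} if $\rv\circ g$ is constant. A steady function $g$ is a \textbf{Hensel root} of a polynomial $\sum a_iZ^i$ with steady coefficients if $\sum a_ig^i=0$ and $v\sum ia_ig^i=\min_i v(a_ig^i)<\infty$. It is then determined by the $a_i$ and $\rv(g)$. A function is \textbf{built} from given steady functions if it is obtained from them and constants in $K$ by field operations, $p$-th roots and Hensel roots, all intermediate results being steady. Since $M(t)^r$ is generated over $M(t)$ by successive Hensel roots, we have:

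\begin{lemma}\label{built}
Every function $g:Q_t\to\U$ given by a formula over $M\cup\RV$ is built from $t$ and constants in $M$. If $g(t)$ is separable over $M(t)$, then no $p$-th roots are needed.
\end{lemma}

\subsection{Definable sets in RV}
A polynomial $P$ over $K$ \textbf{collides} at $r\in\RV^e$ if for $t\in\rv^{-1}(r)$ the value $vP(t)$ exceeds the least value of its monomials. The tuple $r$ is \textbf{independent} if no nonzero polynomial collides at $r$. This is algebraic independence in the graded ring of $\U$, and it agrees with independence in the sense of model theoretic algebraic closure.

\begin{lemma}\label{lift}
a) \ If $s\in\RV$ is algebraic over $r\in\RV^e$, then for some power $q$ of $p$ there is an $(r,s)$-definable function $z$ on $\rv^{-1}(r)$ with $\rv(z)=s^q$ which is a Hensel root of a polynomial over $K[t]$.
\sn
b) \ If $r,r'\in\RV^e$ are interalgebraic, then there is an $(r,r')$-definable bijection $\rv^{-1}(r)\to\rv^{-1}(r')$.
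\end{lemma}
\begin{proof}
a): \ We may assume that $r$ is independent. Take $P(t,Z)\ne0$ of least degree which collides at $(r,s)$, and delete its monomials of nonminimal value. It involves $Z$. Write $P=\Psi(t,Z^q)$ with $q$ a maximal power of $p$. Then $\partial\Psi/\partial Z$ is nonzero, and it does not collide at $(r,s^q)$ by the choice of $P$. Hensel's Lemma gives $z$.
\sn
b): \ Dividing coordinates by functions $z^{1/q}$, we can replace by $1$ all entries of $r$ and $r'$ outside of maximal independent subtuples. By the exchange property, it remains to treat independent tuples which differ only in the first entry. Apply the proof of a) to $s=r'_1\,$. Now $P$ also involves $t_1\,$, and we extract maximal powers $q_1$ and $q$ of $p$ from both $t_1$ and $Z$. Hensel's Lemma applies in both variables. So for fixed $t_2,\ldots,t_e$ the resulting equation defines a bijection $\rv^{-1}(r_1^{q_1})\to\rv^{-1}(s^q)$. We compose it with powers of the Frobenius.
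\end{proof}

By b) and compactness, the class of $\LL(Y,f)$ depends only on $[Y]_e\,$. Hence $\LL$ induces a homomorphism from $\cS:=K_+\RV[*]/\Isp$ to $K_+\VF$.

\begin{lemma}\label{EI}
Take an internal $K$-definable set $Y$, each element of which is interalgebraic with a tuple in $\RV^e$. Then $Y$ is $K$-definably isomorphic to a set in $\RV[e]$.
\end{lemma}
\begin{proof}
Take $y\in Y$, an independent tuple $r$ interalgebraic with it, and $t\in\rv^{-1}(r)$. The algebraic closure $N$ of $K(t)$ is a model over which $y$ is definable, and $\rv(N)$ is algebraic over $y$. As $Y$ is internal, $y$ is definable over a tuple $s$ from $\rv(N)$. So it is interdefinable with the finite set of conjugates $s'$ of $s$ over $y$. These have equal values. Hence the set is coded by the coefficients of $\prod_{s'}(X_0-\sum_i s'_iX_i)$, computed in the graded ring, which lie in $\RV\cup\{0\}$. Thus $y$ is interdefinable with a tuple from $\RV$ having at most $e$ independent entries. Now apply compactness.
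\end{proof}

Set $\bu:=[\kk^\times]_1$ and $\ba:=[\{r\mid 0<vr<\gamma_0\}]_1$ for some positive $\gamma_0\in vK$. Then $\ba+\bu+\bh=\bh$, so that in $\cS$,
\begin{equation}\label{rel}
1+\bh\>=\>\tau\>=\>\ba+\bu+\tau\>.
\end{equation}
The computation of the group $\Lambda_m$ in the next proof is due to Nicaise \cite{N}. We include an argument which covers arbitrary rank.

\begin{lemma}\label{bottom}
Take $Y\in\RV[e]$.
\sn
a) \ For $K$-definable functions $\alpha<\beta$ from $Y$ to $\Gamma$, the subsets of $Y\times\RV$ given by $vr=\alpha(y)$, by $vr>\alpha(y)$, and by $\alpha(y)<vr<\beta(y)$ have the classes $\bu[Y]_e\,$, $\bh[Y]_e$ and $\ba[Y]_e$ in $\cS$.
\sn
b) \ An internal $K$-definable line bundle $W\to Y$ is isomorphic to a set in $\RV[e+1]$ of class $(\bu+\tau)[Y]_e$ in $\cS$.
\end{lemma}
\begin{proof}
a): \ Recall that definable sets in $\Gamma$ have two Euler characteristics. Both are additive, multiplicative and invariant under definable bijections, and they take the values $-1$ and $0$ on an open ray (\cite[Section~9]{HK}). We claim that nonempty $K$-definable sets $P,P'\subseteq\Gamma^m$, $m\geq1$, with the same Euler characteristics satisfy $[v^{-1}P]_m=[v^{-1}P']_m$ in $\cS$.

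Let $\Lambda_m$ be the Grothendieck group of $K$-definable subsets of $\Gamma^m$ modulo $\mathrm{GL}_m(\Z)\ltimes(vK)^m$. It is generated by intersections of half spaces $\ell_i\geq0$. If the linear parts of the $\ell_i$ are dependent, then some choice of conditions $\ell_i\geq 0$ or $\ell_i<0$ is inconsistent, and this expresses the intersection by shorter ones. So $\Lambda_m$ is generated by rational cones, hence by relatively open unimodular cones. Cutting an open quadrant along its diagonal shows that its class is minus that of a ray. Thus a point and a ray generate $\Lambda_m\,$, and $P$ and $P'$ have the same class there. Consequently,
\[
[v^{-1}P]_m+c\>=\>[v^{-1}P']_m+c
\]
for some finite sum $c$ of classes $[v^{-1}P'']_m\,$.

Write $a\leq b$ if $a$ is a summand of $b$ in $\cS$. We have $\bh\leq\tau\leq\bu$ and $\bu+\bh\leq\bh$. So $N\bh\leq\bh$ for all $N$, and as $[\RV^m]_m=(\bu+2\bh)^m$, there is $c'$ with $\bh^m+c+c'=\bh^m$. Both $[v^{-1}P]_m$ and $[v^{-1}P']_m$ have the summand $\tau^m$, and hence $\bh^m$. Adding $c'$ proves the claim.

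Now let $Y\subseteq\RV^l$ and $\gamma\in\Gamma^l$. A monomial transformation over $K$ brings $\gamma$ to the form $(0,\gamma')$ with $\gamma'$ linearly independent over $vK$. The part of $Y$ above $\gamma$ then becomes $V\times v^{-1}(\gamma')$ with $V$ a constructible set over the residue field of $K$. The same holds for its finitely many subsets on which $\alpha$ and $\beta$ are constant. By compactness we may assume that $Y=V\times v^{-1}P$ with $P\subseteq\Gamma^m$ and $V\in\RV[e-m]$, and that $\alpha,\beta$ are functions on $P$. The claim, applied in $\Gamma^{m+1}$, gives a).
\sn
b): \ Take $y\in Y$, and $N$ as in the proof of Lemma~\ref{EI}. The line $W_y$ has a coordinate $W_y\to\kk$ defined over $N$. It is fixed by $\cG_K\,$, so it is defined over a tuple $s_1$ from $\rv(N)$. Let $s_1,\ldots,s_k$ be the conjugates of $s_1$ over $y$, and $\lambda_1,\ldots,\lambda_k$ the corresponding coordinates. Being finitely many and conjugate, these differ by affine maps. By the linear independence of the characters $\nu\mapsto(s_l/s_1)^\nu$, there is a multi-index $\nu$ such that $\sum_l s_l^\nu\lambda_l$ is nonconstant. This is a $y$-definable bijection from $W_y$ onto a set $\{0\}\cup\{r\mid vr=\alpha\}$. Now use compactness and a).
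\end{proof}

\section{The discs in a definable family over the line}\label{sectdisc}
A \textbf{family} over $\U^n$ is a definable map $f:Z\to\U^n$ with internal fibers. In this section, $n=1$ and all families are defined over $E$.

If $f(z)\in M$, then $\cG$ fixes $z$. Otherwise, Lemma~\ref{chart} identifies the orbit of $z$ with some $Q_t\,$. By Lemma~\ref{balls}, the resulting notion of a ball in the orbit does not depend on $t$. Moreover, for each free ball $\beta\ni f(z)$ exactly one ball around $z$ is mapped onto $\beta$. We call it the \textbf{natural component} of $z$ over $\beta$. Its stabilizer in $\cG$ acts transitively on it. Maps between orbits which commute with $f$ and are defined over $M\cup\RV$ send natural components onto natural components.

We now turn their properties into a definition. A \textbf{disc} is a definable set $D\subseteq Z$ which $f$ maps with finite fibers onto an open ball $b$, together with uniformly definable partitions of the sets $D\cap f^{-1}(\beta)$, for all balls $\beta\subseteq b$, into \textbf{components}. A component is called open or closed if $\beta$ is. We require:
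\sn
(D1) \ $D$ is a component, components over points are singletons, each component over $\beta$ is mapped onto $\beta$, and it lies in a component over every larger ball in $b$.
\sn
(D2) \ Among the components around a given point, an open one is the union of the smaller ones, and every other one is the intersection of the larger ones.
\sn
(D3) \ For a component $B$ over a closed ball $\beta$, the set $\bar B$ of components in $B$ over members of $\bar\beta$ is a line, uniformly in $B$. All fibers of $\bar B\to\bar\beta$ have the same cardinality.

\smallskip
Open components are again discs. By (D2) and o-minimality, a finite subset of $D$ with at least two elements lies in a smallest component, and this is closed. A \textbf{disc partition} is an $E$-definable partition of $Z$ into points and discs, with uniformly definable disc structures. It is \textbf{admissible} if the set of its classes is internal, that is, if every class is $\cG$-invariant.

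By Lemma~\ref{chart} and compactness, there is an $E$-definable collection of injections $\phi_s:U_s\to\U$ with the following properties: the index $s$ runs through an internal set, the sets $U_s\subseteq Z$ cover all $z$ with $f(z)\notin M$, and $f$ and $\phi_s$ satisfy an irreducible equation over $M$ which is separable in both variables. We call it an \textbf{atlas}. Write $z\sim_\beta z'$ if for some $s$, the points $\phi_s(z)$ and $\phi_s(z')$ lie in a ball contained in $\phi_s(U_s\cap f^{-1}(\beta))$.

\begin{proposition}\label{exist}
For every large enough finite $E$-definable $S\subset M$, the points over $S$ and the $\sim_b$-classes for the $S$-balls $b$ form an admissible partition.
\end{proposition}
\begin{proof}
If $\beta$ is free, then so is every ball in $\phi_s(U_s\cap f^{-1}(\beta))$, since $\phi_s^{-1}(M)$ is fixed by $\cG$. So the classes of $\sim_\beta$ are the natural components. By Lemma~\ref{balls} they satisfy (D1) and (D2). They satisfy (D3) by transitivity, the line structures given by the various $\phi_s$ being compatible by Lemma~\ref{lines}. Hence Lemma~\ref{spread} yields a disc partition.

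A class which contains a point over $M$ is $\cG$-invariant. Any other class lies over a free $S$-ball. Such a ball is some $Q_x\,$, so the class is an orbit.
\end{proof}

\begin{lemma}\label{unique}
Take a disc $D$ of any disc partition and a free ball $\beta\subseteq f(D)$. Then the components of $D$ over $\beta$ are natural.
\end{lemma}
\begin{proof}
We first show that the natural component $B$ of $z\in D$ over $\beta$ lies in the component of $z$. By (D2) we may assume that $\beta$ is open. By transitivity, each point of $B$ lies in a component over $\beta$ of some disc of the partition. These components form an internal set, as they all meet one fiber of $f$. Identify $B$ with an open ball in $\U$. A definable map from $B$ to an internal set is constant on the sets $Q_t$ formed over a field of definition, and $B$ contains such sets of any radius exceeding its own. So the maximal balls provided by Lemma~\ref{cong} cannot be proper subballs of $B$, and the map is constant.

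Suppose that some component over $\beta$ contains two natural ones, and fix $x\in\beta$. Since $D$ has finitely many points over $x$, there is a smallest ball $\beta'\ni x$ over which a component $C$ of $D$ contains two natural ones, and $\beta'$ is closed. The members of $\bar C$ which meet $f^{-1}(x)$ are natural by minimality. So are all other members, being conjugate to these. Hence the line $\bar C$ contains two disjoint infinite definable subsets, which is impossible.
\end{proof}

Take an admissible partition $\cP$ and a finite $E$-definable $S\subset M$. We obtain $\cP_S$ by cutting each disc which meets $f^{-1}(S)$ into its points over $S$ and its components over $S$-balls. Each orbit lies in a class of $\cP$, and by Lemma~\ref{unique} it lies in a class of $\cP_S\,$. Together with Lemma~\ref{spread}, this gives:

\begin{corollary}\label{common}
The partition $\cP_S$ is admissible. If $\cP'$ is another admissible partition, then $\cP_S$ and $\cP'_S$ have the same classes for all large enough $S$.
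\end{corollary}

\begin{lemma}\label{bundle}
Take families $W$ and $Z$ and an $E$-definable line bundle $W\to Z$ over $\U$. For the partitions of Proposition~\ref{exist} with $S$ large enough, the discs of $W$ form a line bundle over the set of discs of $Z$.
\end{lemma}
\begin{proof}
A finite group $A$ of automorphisms of a line acts by affine maps in every coordinate $\xi$. The quotient is a line with the coordinates $\prod_{a\in A}a(\xi)$, because each of these generates the ring of invariants in $\kk[\xi^{1/p^\infty}]$ up to $p$-th roots.

By Lemma~\ref{spread} it suffices to consider the natural component $B$ of some $z\in Z$ over a free ball $\beta$. Since $W_z$ is internal, Lemma~\ref{chart} gives $t$, algebraic over $M(f(z))$, such that all points of $W_z$ are definable over $M\cup\RV\cup\{t\}$. Let $H\subseteq\cG$ be the stabilizer of the ball around $t$ which corresponds to $\beta$. By Lemma~\ref{balls}, $B=Hz$, and the natural components of $W$ above $B$ are the $H$-orbits. They form the quotient of $W_z$ by the stabilizer $H_z\,$, which acts through a finite group. So they form a line. This structure is the same for all $z\in B$, as $H$ is transitive on $B$ and fixes the quotient pointwise.
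\end{proof}

\begin{lemma}\label{quot}
Take two families $Z_1,Z_2$ and $E$-definable surjections $q_i:Z_i\to Z_0\,$. Assume that both are bijective, or that the fibers of both form disc partitions without points. Then there is an $E$-definable partition of $Z_0$ whose pullbacks to $Z_1$ and $Z_2$ are admissible, with discs corresponding to discs.
\end{lemma}
\begin{proof}
Choose admissible partitions $\cP_i$ of $Z_i\,$. Call $A\subseteq Z_0$ \emph{good} if for both $i$, the set $q_i^{-1}(A)$ is an open component of a disc of $\cP_i\,$. The good sets around a point form a definable chain, whose union is good by (D2) unless the chain is empty. We partition $Z_0$ into the maximal good sets and the remaining points. Both pullbacks are disc partitions. It remains to show that the orbit $T$ of each $z\in Z_0$ lies in one class.

Assume that $z$ is not fixed by $\cG$. Then $q_i^{-1}(z)$ has no point over $M$. By Lemma~\ref{unique} it is a ball in an orbit $T_i\,$, and so $T_i=q_i^{-1}(T)$. Take a ball $B$ with $q_1^{-1}(z)\subseteq B\subseteq T_1\,$. By Lemma~\ref{cong}, the definable set $q_2^{-1}q_1(B)$ consists of finitely many maximal balls. Each is a union of fibers, and by the same lemma it corresponds to a finite union of balls in $B$. As these cover $B$, (F1) shows that there is only one.

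By symmetry, the chains of balls in $T_1$ and $T_2$ containing the fibers over $z$ correspond to each other. Open balls correspond to open balls, as in Lemma~\ref{balls}. By Lemma~\ref{unique} they give good sets around $z$, and these exhaust $T$.
\end{proof}

\section{The decomposition of a definable set into polydiscs}\label{sectdec}
Take a definable set $C$ and a definable bijection $t=(t_1,\ldots,t_e)$ from $C$ onto $\rv^{-1}(r)$, where $r\in\RV^e$. Dividing by constants, we \textbf{normalize} the $t_j$ so that they have values in $1+\cM$. Let $\cH(t)$ be the henselization of $\cO[t]$ at the ideal generated by $\cM$ and the $t_j-1$. It is a normal local domain, and its elements are definable functions $C\to\cO$. Its reduction modulo $\cM$ is a regular local ring. By the universal property, an $\cO$-automorphism which fixes the $t_j$ modulo an ideal fixes all of $\cH(t)$ modulo this ideal.

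\begin{lemma}\label{ring}
Set $R=\cH(t)$ and $\bar R=R/\cM R$.
\sn
a) \ Every nonzero $g\in R$ is of the form $ag_0$ with $a\in\cO$, $va=\inf_C vg$ and $g_0\in R\setminus\cM R$. If $vg$ is constant, then $g_0$ is a unit.
\sn
b) \ Take nonunits $g_1,\ldots,g_e\in R$ such that $\bar R/(g)$ has finite dimension $N$. Then $R$ is free of rank $N$ over the henselization of $\cO[g]$. The map $g:C\to\cM^e$ is onto. Its fibers have at most $N$ points, and exactly $N$ if the Jacobian has no zero.
\end{lemma}
\begin{proof}
a): \ The infimum exists by o-minimality. The ring $R$ is the intersection of the valuation rings dominating it, and each of them gives a point of $C$ in an elementary extension of $\U$. Hence $g/a\in R$, and also $a/g\in R$ if $vg$ is constant.
\sn
b): \ The extension is quasi-finite at the closed point, hence finite because the rings are henselian. It is flat modulo $\cM$, being a finite extension of regular local rings there. So it is flat by the fiberwise criterion. The assertions on points follow since $\U$ is algebraically closed.
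\end{proof}

By a) and Hensel's Lemma, a nonzero function built without $p$-th roots from constant multiples of units of $R$ is again such a multiple.

\begin{lemma}\label{invar}
Take a finite group $H$ of $\cO$-automorphisms of $R=\cH(t)$, with $t$ normalized, and set $N=3|H|-1$. Assume that for each $\sigma\ne1$ there are an index $j(\sigma)$ and $a_\sigma\in\cM\setminus\{0\}$ such that
\begin{equation}\label{sep}
\sigma t_{j(\sigma)}-t_{j(\sigma)}\in a_\sigma R^\times\quad\mbox{and}\quad \sigma t_i-t_i\in a_\sigma^NR\;\mbox{ for }i\ne j(\sigma)\>.
\end{equation}
Then there is a bijection $T:C/H\to(1+\cM)^e$ with $R^H=\cH(T)$. Each $T_j$ is a rational function over $\mathbb{F}_p$ in the $\sigma t_i\,$, homogeneous in the conjugates of each $t_i\,$.
\end{lemma}
\begin{proof}
We proceed by induction on $|H|$. Choose $h\ne1$ with $va_h$ maximal, and set $j=j(h)$. We have $(\sigma-1)R\subseteq a_\sigma R$ for all $\sigma\ne 1$. Hence $\sigma h-h\sigma$ maps $R$ into $a_\sigma a_hR$, and $h^p-1=(h-1)^p$ maps it into $a_h^pR$. By maximality, $h$ is central of order $p$. Write
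\[
\Pi(X)\>:=\>\prod_{l=0}^{p-1}(X-h^lt_j)\>=\>X^p+\sum_{0<k<p}c_kX^k-t'_j\>.
\]
Then $c_k\in a_hR$, $t'_j\equiv t_j^p$ modulo $a_h\,$, and $\Pi'(t_j)\in a_h^{p-1}R^\times$. By Euler's formula, $w:=t_j^{p-1}/\Pi'(t_j)$ satisfies $\sum_lh^lw=1$. For $i\ne j$ we set $t'_i:=\sum_lh^l(wt_i)$. Then
\begin{equation}\label{close}
t'_i-t_i\>=\>\sum_l h^l(w)(h^lt_i-t_i)\>\in\>a_h^{N-p+1}R\>.
\end{equation}
By Lemma~\ref{ring}, $R$ is free over $R':=\cH(t')$ with basis $1,t_j,\ldots,t_j^{p-1}$. Since $h$ acts freely, $t'$ identifies $C/\langle h\rangle$ with $(1+\cM)^e$, and $R'$ is the ring of invariants of $h$.

We verify (\ref{sep}) for $H/\langle h\rangle$, $t'$ and $N'=(N-p+1)/p=3|H|/p-1$. As $R$ is free over $R'$, we may do so in $R$. Take $\sigma\notin\langle h\rangle$, and recall that $a_\sigma$ divides $a_h\,$.

Assume first that $j(\sigma)\ne j$. Since $h$ is central, $\sigma$ fixes each $h^lt_j\,$, and hence $t'_j\,$, modulo $a_\sigma^N$. By (\ref{close}), condition (\ref{sep}) holds with the same $j(\sigma)$ and $a_\sigma\,$.

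Now assume that $j(\sigma)=j$. By (\ref{close}), $\sigma t'_i-t'_i\in a_\sigma^{pN'}R$ for $i\ne j$. Each $\sigma'=h^{-l}\sigma$ satisfies $va_{\sigma'}\geq va_\sigma\,$, and equality holds by symmetry. It fixes the $t_i\,$, $i\ne j$, modulo $a_\sigma^N$, so $j(\sigma')=j$. Therefore $\Pi(\sigma t_j)\in a_\sigma^pR^\times$. As $\sigma t_j$ is a root of $\sigma\Pi$,
\[
\Pi(\sigma t_j)\>=\>\sigma t'_j-t'_j+\sum_{0<k<p}(c_k-\sigma c_k)(\sigma t_j)^k\>.
\]
Let $J$ be the ideal of $R$ generated by all $\sigma t'_i-t'_i\,$. Since $c_k\in a_hR'$, the last sum lies in $a_hJ$. So $J\subseteq a_\sigma^pR+a_hJ$, and Nakayama's Lemma gives $J\subseteq a_\sigma^pR$. Hence $\sigma t'_j-t'_j\in a_\sigma^pR^\times$, and (\ref{sep}) holds with $a_\sigma^p$ in place of $a_\sigma\,$.
\end{proof}

We will now construct a cover to which this lemma can be applied. All data in the following proposition are $K$-definable.

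\begin{proposition}\label{tower}
Take a family $x:Z\to\U^n$, a finite group $G_0$ acting on $Z$ over $\U^n$, a finite set $\Phi$ of functions $Z\to\U$, and a map $\rho$ from $Z$ to an internal set. Then there are a finite group $G_1\,$, a set $\tilde Z$ with an action of $G=G_0\times G_1\,$, a $G_0$-equivariant principal $G_1$-cover $\tilde Z\to Z$, a $G$-invariant partition of $\tilde Z$ into an internal set of \textbf{cells}, functions $t_1,\ldots,t_n$ on $\tilde Z$, and an integer $d$, such that the following holds on each cell.
\sn
a) \ The map $t$ is a bijection onto $\rv^{-1}(r)$ for some $r\in(\RV\cup\{0\})^n$. The members of $\Phi$ are built from $t$, and $\rho$ is constant.
\sn
b) \ For $\sigma\in G$, the function $t_j\circ\sigma$ is \textbf{of level $j$}, that is, it is built without $p$-th roots from $t_j$ and functions built from $t_1,\ldots,t_{j-1}\,$. It is zero if and only if $t_j$ is.
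\sn
c) \ If $t_j\ne0$, then there is $F_j$ of level $j$ such that $F_j\circ\sigma-F_j$ is steady for all $\sigma$ which stabilize the cell. As a function of $t_j$ alone, $F_j$ maps onto a fiber of $\rv$ and takes each value at most $d$ times. Its Taylor coefficients $F_j^{(1)},\ldots,F_j^{(d)}$ with respect to $t_j$ are steady, and $F_j^{(1)}\ne0$.
\end{proposition}
\begin{proof}
If $n=0$, then $Z$ is internal, the members of $\Phi$ have values in $K$, and we take the points as cells. Let $n>0$. We first fix $x_1,\ldots,x_{n-1}$ and work over $E=K(x_1,\ldots,x_{n-1})$, with $f=x_n\,$. Choose a $G_0$-invariant atlas. The values of all $\phi_s$ on one fiber of $f$ form an internal subset of $\U$. So their number is finite, and bounded by some $d$.

The natural components $D$ over a free open ball $b$ have the following properties, by Lemmas~\ref{balls} and~\ref{built}.
\sn
(i) \ Each $U_s$ contains $D$ or misses it, and at least one contains it. There are only finitely many restrictions $\phi_s|_D\,$. Their images are open balls, and only finitely many such balls occur as $D$ varies over $b$.
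\sn
(ii) \ The $\phi_s|_D$ are steady and $\rho|_D$ is constant. The members of $\Phi$ are built on $D$ from any $\phi_s|_D$ and constants in $M$. So are $f$ and the other $\phi_{s'}|_D\,$, and these without $p$-th roots.
\sn
(iii) \ The first $d$ Taylor coefficients of $f$ with respect to $\phi_s\,$, computed from their equation, are steady on $D$, and the first one is nonzero.
\sn
For (i), fix a point of $b$. Then $\phi_s|_D$ is determined by its value at one point of $D$ above it, and this value also determines the image.

By Lemma~\ref{spread}, we may assume that (i)--(iii) hold for all discs of the $G_0$-invariant partition of Proposition~\ref{exist}. Then each $\phi_s(D)$ has the form $c+\rv^{-1}(r)$ with $c\in M$. Indeed, if $f(D)$ is free, then $\phi_s(D)$ is an orbit. Otherwise the $S$-ball $f(D)$ is $M$-definable, and by (i) so is $\phi_s(D)$. By compactness there is a finite $E$-definable set $S'\subset M$ which contains $S$, enough such centers $c$, the constants needed in (ii), and the values of $\Phi$ on $f^{-1}(S)$. Let $\Theta(D)$ be the finite nonempty set of those functions $\phi_s|_D-c$, $c\in S'$, whose image is a fiber of $\rv$. For a point of the partition, let $\Theta$ consist of the zero function.

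Now let $x_1,\ldots,x_{n-1}$ vary, and choose these data uniformly. Let $Y$ be the set of classes. Let $Y'$ be the set of triples consisting of a class $D$, an enumeration of $\Theta(D)$, and an enumeration of $S'$. We may assume that $|\Theta(D)|$ and $|S'|$ are constant. Indeed, we can treat finitely many $G_0$-invariant pieces separately, and then multiply each cover by the groups of the others. So $Y'\to Y$ is a principal cover for a product $G'$ of two symmetric groups, and $Y'$ is a family over $\U^{n-1}$.

We apply the induction hypothesis to $Y'$ and $G_0\times G'$. As functions we take the enumerated members of $S'$ and their differences. As map to an internal set we take the one which records:
\sn
$\bullet$ \ the value of $\rho$, the images of the members of $\Theta(D)$, and $\rv$ of the Taylor coefficients in (iii),
\sn
$\bullet$ \ for a disc, the position of the first $c\in S'$ such that $f(D)-c$ is a fiber of $\rv$, and this fiber,
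\sn
$\bullet$ \ for each of the finitely many sequences of operations needed in (ii), the set of tuples in $\RV\cup\{0\}$ which occur as $\rv$ of its intermediate results when it is carried out on $D$.
\sn
The sets in the last item are coded in an internal set because $\RV$ is stably embedded. They ensure that one and the same sequence of operations, with steady results, works on all discs above a cell.

We obtain a cover $\tilde Y'$ with cells and functions $t_1,\ldots,t_{n-1}\,$. We set $\tilde Z=Z\times_Y\tilde Y'$ and pull back the cells. We let $t_n$ be the first member of $\Theta(D)$, and $F_n=x_n-c$ with $c$ as in the second item. Each $t_n\circ\sigma$ is a member of $\Theta(D)$. Since $x_n$ is $G$-invariant, $F_n\circ\sigma-F_n$ is a difference of two members of $S'$. So a), b) and c) hold.
\end{proof}

We apply the proposition to the set $X$ and the map $\rho$ of Theorem~\ref{MT1}, with $G_0=1$. Then $G$ acts freely. We fix a cell $C$ with stabilizer $H$ and omit the coordinates which vanish on $C$. Let $t_1,\ldots,t_e$ be the others.

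\begin{lemma}\label{frob}
Take a large enough power $q$ of $p$, and replace each $t_j$ by $t_j^{1/q^{e-j}}$. Then every $\sigma\in G$ induces an isomorphism between the rings $\cH(t)$ of $C$ and of $\sigma C$, and $H$ satisfies (\ref{sep}).
\end{lemma}
\begin{proof}
For large $q$, each of the finitely many functions of level $j$ in b) and c) is a constant times a unit of $\cH(t_1^{1/q},\ldots,t_{j-1}^{1/q},t_j)$. Taking roots yields the first assertion.

We return to the original $t_j$ and normalize them. For $1\ne\sigma\in H$ we consider the distances
\[
\lambda_i\>:=\>\inf_C v(\sigma t_i-t_i)\>\geq\>0\>.
\]
Not all of them are $\infty$. Let $j$ be the least index such that, for some positive integer $m$, we have $\lambda_j\leq m\lambda_i$ for all $i$. Then for $i<j$, the value $\lambda_i$ exceeds every multiple of $\lambda_j\,$. We claim that $v(\sigma t_j-t_j)$ is constant.

We work in the $\sigma$-stable ring $R=\cH(t_1^{1/q^{j-1}},\ldots,t_{j-1}^{1/q},t_j)$, and scale $F=F_j$ so that its image is $1+\cM$. First, $F^{(k)}$ is a unit for some $k$ with $1\leq k\leq d$. To see this, fix $t_1,\ldots,t_{j-1}\,$. By surjectivity, the reduction of $F-1$ is nonzero, of order $k\geq 1$ say. Lemma~\ref{ring} shows that the fibers have $k$ points, so $k\leq d$.

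Write $\eta:=\sigma t_j-t_j=a\eta_0$ as in Lemma~\ref{ring}. Modulo $\cM a^dR$, the automorphism $\sigma$ fixes the other coordinates of $R$. So Taylor's formula gives
\[
(F-\sigma F)+\sum_{k=1}^dF^{(k)}a^k\eta_0^k\>\in\>\eta^{d+1}R+\cM a^dR\>.
\]
Regard the left hand side as a polynomial in $\eta_0\,$. By c), each coefficient is a constant times a unit, and the least value of these constants is at most $d\cdot va$. Divide by a constant of least value and reduce modulo $\cM$. We obtain $\sum_{k\leq d}u_k\bar\eta_0^k\in\bar\eta_0^{d+1}\bar R$, where each $u_k$ is zero or a unit, and not all are zero. As $\bar R$ is a local domain and $\bar\eta_0\ne0$, the lowest term shows that $\bar\eta_0$ is a unit. This proves the claim. Since $\eta$ has values in $\cM$, it also follows that $\lambda_j>0$.

Taking the roots replaces $\lambda_i$ by $\lambda_i/q^{e-i}$. For $i<j$ this still exceeds every multiple of $\lambda_j/q^{e-j}$. For $i>j$ it is at least $q/m$ times this value. So (\ref{sep}) holds with $j(\sigma)=j$ as soon as $q\geq 3m|H|$. Since $H$ is finite, one $q$ serves for all $\sigma$.
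\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT1}]
Let $Y$ be the internal set of $G$-orbits of cells. Let $y$ be the orbit of $C$, and $X_y=C/H$ its image in $X$. The sets $X_y$ partition $X$, and $\rho$ is constant on each. Lemmas~\ref{frob} and~\ref{invar} give a bijection $T:X_y\to\rv^{-1}(r)$ with $r\in\RV^e$. By homogeneity the normalizing constants are not needed to define $T$, so it is definable over the code of $C$. The ring $R_y=\cH(T)$ of functions on $X_y$ is the same for all cells in the orbit.

It remains to descend from $C$ to $y$. The code of $C$ is algebraic over $r$. Indeed, for a fixed point of $\rv^{-1}(r)$, its preimages under the conjugates of $T$ over $r$ lie in an internal, hence finite, subset of $X$. So by Lemma~\ref{EI}, the code is interdefinable with a tuple $s$ from $\RV$. By Lemma~\ref{lift}~a), there are a power $q$ of $p$ and a tuple $z$ of $s$-definable functions, constant multiples of units of $R_y\,$, with $\rv(z)=s^q$. We may assume that these units are $p$-th powers.

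Let $s_1,\ldots,s_k$ be the conjugates of $s$ over $y$, and $T_l\,$, $z_l$ the corresponding tuples of functions on $X_y\,$. For every multi-index $\nu$ and $1\leq j\leq e$, the function
\[
g_{\nu j}\>:=\>\sum_{l=1}^k z_l^\nu\,T_{lj}
\]
is $y$-definable. Its summands all have the same value. After division by a constant of this value it lies in $R_y\,$. Its differential at the closed point of $R_y/\cM R_y$ is then a nonzero multiple of $\sum_l(s_l/s_1)^{q\nu}\omega_{lj}\,$, where $\omega_{lj}$ is a nonzero multiple of $d\log T_{lj}$ which does not depend on $\nu$. By the linear independence of characters, these differentials span the cotangent space. Choose $e$ of the $g_{\nu j}$ whose differentials form a basis. By Lemma~\ref{ring}~b), they give a $y$-definable bijection from $X_y$ onto a product of open balls.

Each of these balls is $\cG_K$-invariant. So it has a point in $K$, or it is an orbit. In both cases, a translate of it by an element of $K$ is a union of fibers of $\rv$. By compactness, $X$ is therefore $K$-definably isomorphic to a finite disjoint union of sets
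\[
\{(x,y,r)\mid (y,r)\in Y^*,\;\rv(x)=r\}\quad\mbox{ with }\;Y^*\subseteq Y\times\RV^{e},\;e\leq n\>.
\]
For fixed $x$, the possible $y$ form an internal set which embeds in $X$. Hence $Y^*\to\RV^e$ has finite fibers, and by Lemma~\ref{EI} we may take $Y^*$ in $\RV[e]$.
\end{proof}

\section{The integral of a definable family}\label{sectint}
In this section, families $x:Z\to\U^n$ are $K$-definable. We say that $Z$ has \textbf{weight $\leq e$} if each $z\in Z$ is interalgebraic over $x(z)$ with a tuple in $\RV^e$. For $n\geq1$, Proposition~\ref{exist} and compactness give a $K$-definable partition of $Z$ which, for each value of $(x_1,\ldots,x_{n-1})$, is admissible with respect to $x_n\,$. Its discs and its points form two families $Y^\circ$ and $Y^\bullet$ over $\U^{n-1}$.

\begin{lemma}\label{weight}
If $Z$ has weight $\leq e$, then $Y^\bullet$ has weight $\leq e$ and $Y^\circ$ has weight $\leq e+1$. A definable set of discs, each containing a point algebraic over $x_1,\ldots,x_{n-1}$ in its image, has weight $\leq e$.
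\end{lemma}
\begin{proof}
Set $E=K(x_1,\ldots,x_{n-1})$. A class containing a point $z$ over $M$ is interalgebraic with $z$ over $M$. By Lemma~\ref{unique}, every other class is the orbit $D$ of some $z$, with image $c+\rv^{-1}(r)$ and $c\in M$. Take $s\in\RV^e$ interalgebraic with $z$ over $M(x_n)$. The finite set of conjugates of $s$ over $M$ and $z$ does not change when $z$ is moved by $\cG$. So $(r,s)$ is algebraic over $M$ and $D$.

Conversely, take an automorphism $\sigma$ fixing $M$, $r$ and $s$. After composing it with an element of $\cG$, which does not change $\sigma D$, we may assume that it fixes $x_n\,$. Then there are only finitely many possibilities for $\sigma z$.
\end{proof}

For a family of weight $\leq e$ we define $\int_eZ\in\cS$ recursively. If $n=0$, it is the class $[Z]_e$ given by Lemma~\ref{EI}. Otherwise,
\begin{equation}\label{defint}
\int_eZ\>:=\>\int_{e+1}Y^\circ+\int_eY^\bullet\>.
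\end{equation}

\begin{proposition}\label{welldef}
The integral does not depend on the partitions chosen. Moreover:
\sn
a) \ It is additive and invariant under $K$-definable bijections over $\U^n$, and $\int_{e+1}Z=\tau\int_eZ$.
\sn
b) \ For $K$-definable functions $\alpha<\beta$ from $Z$ to $\Gamma$, the subsets of $Z\times\RV$ given by $vr>\alpha$ and by $\alpha<vr<\beta$ have $\int_{e+1}$ equal to $\bh\int_eZ$ and $\ba\int_eZ$.
\sn
c) \ If a family $W$ of weight $\leq e+1$ is a line bundle over $Z$, then $\int_{e+1}W=(\bu+\tau)\int_eZ$.
\end{proposition}
\begin{proof}
For $n=0$ this is Lemma~\ref{bottom}. Assume that all assertions hold for $n-1$. Once (\ref{defint}) is known to be independent of the partition, a) is clear and c) follows from Lemma~\ref{bundle}. For b), use Lemma~\ref{spread} to make $\alpha$ and $\beta$ constant on the discs $D$ of $Z$, and partition the two subsets by the sets $D\times\{r\}$ and points.

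By Corollary~\ref{common} and compactness, it remains to compare $\cP$ with $\cP_S\,$, where the finite set $S$ depends definably on $x_1,\ldots,x_{n-1}\,$. For a disc $D$ of $\cP$, let $P_D$ be its set of points over $S$. We use induction on the maximum of the $|P_D|$. Let $Y_1$ and $Y_2$ be the sets of discs with $|P_D|=1$ and $|P_D|\geq 2$. Both have weight $\leq e$. For a disc in one of them, let $B_D$ be the smallest component containing $P_D\,$. Let $\alpha$ and $\beta$ be the radii of the images of $D$ and $B_D\,$, with $\beta=\infty$ on $Y_1\,$.

Take a closed component $B\supsetneq B_D\,$. Exactly one member of $\bar B$ meets $P_D\,$. No other member has the same image, since it would also meet $P_D\,$. So by (D3), $\bar B$ is mapped bijectively onto the line of the image of $B$. Let $A_D$ be the set of members of all these $\bar B$ which miss $P_D\,$. Then $\rv(x_n-c)$, for any $c$ in the image of $P_D\,$, identifies $A_D$ with $\{r\mid\alpha<vr<\beta\}$. This identification does not depend on $c$.

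We replace each $D\in Y_1$ by the discs in $A_D$ and the point $B_D\,$. We replace each $D\in Y_2$ by the discs in $A_D$ and $\bar B_D\,$. By the induction hypothesis on $n$, the contribution $\tau\int_eY_1+\tau\int_eY_2$ to (\ref{defint}) is changed into
\[
(\bh+1)\int_eY_1\>+\>(\ba+\bu+\tau)\int_eY_2\>.
\]
By (\ref{rel}), this is the same element. The new partition is admissible, as it is refined by $\cP_S\,$, and the maximum of the $|P_D|$ has dropped. When it reaches $0$, we have arrived at $\cP_S\,$.
\end{proof}

\begin{proposition}\label{fubini}
The integral is invariant under permutations of $x_1,\ldots,x_n\,$.
\end{proposition}
\begin{proof}
It suffices to exchange two adjacent coordinates, which we call $x$ and $y$. We first eliminate the later coordinates, and adjoin values of the earlier ones to obtain a field $E$. So we have a family $Z\to\U^2$ over $E$. By additivity and compactness, it suffices to cut $Z$ into finitely many $E$-definable pieces on each of which the two orders of elimination can be made to produce the same sets, with the same index $e$.

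We call a product $R=b_1\times b_2$ of open balls a \textbf{rectangle}. It is free if it meets no plane curve defined over $M$. Then $b_2$ is free over $E(x)$ for each $x\in b_1\,$, and $b_1$ is free over $E(y)$ for each $y\in b_2\,$.

Choose admissible partitions with respect to $y$, uniformly in $x$, and call their components \emph{vertical}. Let $Z(y)$ be the set of vertical components over open balls containing $y$. Via $x$, this is a family defined over $E(y)$, and we choose admissible partitions of it, uniformly in $y$. We do the same with $x$ and $y$ exchanged, and speak of \emph{horizontal} components.

\smallskip
Take a free rectangle $R$. Let $Z_R$ be the set of vertical components over the sets $\{x\}\times b_2\,$, $x\in b_1\,$. For every $y\in b_2$ it is a union of natural components of $Z(y)$ over $b_1\,$. So by Lemma~\ref{unique} it is partitioned into discs. We claim that these discs and their components do not depend on $y$, and that their line structures are compatible.

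If $b_1$ is free over $E(y,y')$, then the claim for $y$ and $y'$ follows from Lemmas~\ref{unique} and~\ref{lines}, applied over this field. For arbitrary $y\ne y'$ in $b_2\,$, take $x\in b_1$ and let $N$ be the algebraic closure of $E(x,y,y')$. Choose $y''\in b_2$ with $v(y''-y)=v(y''-y')\notin vN$. It suffices to show that $b_1$ is free over $E(y,y'')$, and likewise over $E(y',y'')$.

Suppose that $c\in b_1$ is algebraic over $E(y,y'')$. It does not lie in the algebraic closure $M_1$ of $E(y)$, so $M_1(c)$ has a larger value group than $M_1\,$. Factoring polynomials, we find $c_0\in M_1$ with $v(c-c_0)\notin vM_1\,$. This value lies in $vM_1+\mathbb{Q}\,v(y''-y)$, hence not in $vN$. So it differs from $v(x-c_0)$, which gives $v(x-c_0)\geq v(x-c)$. Then $c_0\in b_1\,$, a contradiction. This proves the claim.

For each $y\in b_2\,$, sending a point to its vertical component maps every horizontal component over $b_1\times\{y\}$ onto a disc of $Z_R\,$, since both are natural over $E(y)$. By the claim, the preimages in $Z$ of the discs of $Z_R$ are therefore the classes of the equivalence relation generated by the vertical and the horizontal components over $R$. We call them \emph{blocks}. This description is symmetric in $x$ and $y$. So each block is a union of vertical components which form a disc, and also a union of horizontal components which form a disc. The statement is finitary. By compactness it holds for all rectangles which miss the zeros of some nonzero $P\in E[X,Y]$. We may assume that $XY$ divides $P$.

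\smallskip
Take $(x,y)$ with $P(x,y)\ne0$, and let $b_2$ be the largest ball around $y$ without a zero of $P(x,Y)$. It is open of radius
\[
\delta(x,y)\>=\>\max_{j\geq1}\,\frac{1}{j}\left(vP(x,y)-vP^{(j)}(x,y)\right),
\]
where the $P^{(j)}$ are the Taylor coefficients with respect to $Y$. This function is locally constant. Let $b_1$ be the largest open ball around $x$ on which $P(\cdot,y)\ne0$ and $\delta(\cdot,y)$ is constant. This condition on a point $x'$ says that $b_2$ is a maximal ball without a zero of $P(x',Y)$, so it does not depend on $y\in b_2\,$. Hence these rectangles partition the set where $P\ne0$.

The ball $b_2$ contains the $\cG_{E(x)}$-orbit of $y$, and $b_1$ contains the $\cG_{E(y)}$-orbit of $x$. So over this set, the vertical components over our rectangles form admissible partitions, and so do the horizontal ones. Let $Z_1$ and $Z_2$ be the sets of their classes. Both map onto the set $Z_0$ of blocks, with discs as fibers. Lemma~\ref{quot} provides second partitions with the same set of classes. All classes in both steps are discs, so the two orders give the same result.

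Finally, the zero set of $P$ consists of finitely many lines parallel to the axes and a remainder on which $x$ and $y$ have finite fibers. Over the remainder, the partition into points is admissible in the first step for either order, and Lemma~\ref{quot} with $q_i=\mathrm{id}$ handles the second step. Over the lines, one of the two steps can be done by points in either order, and the other by the same partition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
We have seen after Lemma~\ref{lift} that $\LL:\cS\to K_+\VF$ is a well defined homomorphism. It is onto by Theorem~\ref{MT1}.

Take a $K$-definable set $X$ with two $K$-definable maps $x:X\to\U^n$ and $x':X\to\U^{n'}$ with finite fibers. Both make $X$ a family of weight $\leq0$. For the family $(x,x')$, the coordinates $x'$ can be eliminated using partitions into points. So it has the same integral as the family $x$. By Proposition~\ref{fubini} and symmetry, it also has the same integral as the family $x'$. Hence $\int_0$ is well defined on $K_+\VF$, and it is additive.

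For $X=\LL(Y,f)$ we use the projection to $\U^e$. In each step, the fibers of $\rv$ in the last coordinate form an admissible partition into discs. Therefore $\int_0\LL(Y,f)=[Y]_e\,$. So $\int_0$ is a left inverse of $\LL$, and $\LL$ is injective.
\end{proof}

\end{document}
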